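\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\alc}{\mathfrak a}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\SU}{SU}

\begin{document}

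\title[Conformal blocks and K-moduli]{Conformal blocks and the boundary of the K-moduli space of bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xu and Zhuang asked for a modular interpretation of the limits, in the K-moduli space, of the moduli spaces of bundles with fixed determinant on a degenerating curve. We answer this in rank two, in every genus $g\geq 3$, at a very general point of every boundary divisor and of every boundary stratum without separating lines. The limit is given by an algebra of conformal blocks, provided that the degree is distributed correctly among the components: the side of smaller genus of each separating node must have odd degree. Every other distribution is K-unstable. In rank $r$ and large genus, we show that this degree has to be as close as possible to $r/2$. As an application, we compute the pullback of the CM line bundle to $\Mbar_g$ in rank two and odd degree, and deduce that elliptic tails are contracted.
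\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$. The moduli space $\SU_C(r,d)$ of semistable bundles of rank $r$ with fixed determinant of degree $d$ is a Fano variety. Its homogeneous coordinate ring is a sum of spaces of conformal blocks \cite{BL,LS}, and these spaces extend to vector bundles on the moduli stack of stable pointed curves \cite{TUY}. Manon \cite{Manon} showed that the multiplication extends as well. Belkale--Gibney \cite{BG} and Moon--Yoo \cite{MY} proved that the resulting algebras are finitely generated.

This gives a supply of degenerations of $\SU_C(r,d)$. Let $(C,\bm p)$ be a stable pointed curve, and let $V_k(C,\bm p)$ be the space of conformal blocks for $\mathfrak{sl}_r$ at level $k$, with the weight $k\omega_1$ at each marked point. Put
$$X(C,\bm p)\,=\,\Proj\bigoplus_{k\geq 0}V_k(C,\bm p).$$
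We call the number of marked points on a subcurve its \emph{degree}. If $C$ is smooth of degree $d$, then $X(C,\bm p)\cong \SU_C(r,d)$. If $C$ is reducible, there is a choice to be made, since the degree can be distributed among the components in several ways. The degeneration of \cite{BG} is the one with no marked points.

A second source of degenerations is K-stability. K-semistable $\QQ$-Fano varieties of given dimension and volume have a projective moduli space, on which the CM line bundle is ample \cite{LXZ,XZ20}. Hence a family of them over a punctured disc has a canonical limit. Xu and Zhuang \cite[Problem 9]{XZ} pose the following problems.
\begin{enumerate}
\item Show that $\SU_C(r,d)$ is K-stable for every smooth curve $C$.
\item Give a modular interpretation of the limiting points in the K-moduli space.
\end{enumerate}

For $r=2$, $d$ odd and $g\geq3$, Keller \cite{Keller} proved (1) for a general curve by a degeneration argument, and Cheltsov--Ross \cite{CR} proved it for every curve. In arbitrary rank, Wang--Wen \cite{WW} proved that the tangent sheaf is slope stable. This paper concerns problem (2). We determine which of the varieties $X(C,\bm p)$ is the limit.

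A \emph{separating line} of a stable curve is a smooth rational component all of whose nodes are separating. Curves with a separating line form a subset of codimension three in $\Mbar_g$. By a \emph{stratum} we mean the locus of stable (pointed) curves with a given dual graph.

\begin{theorem}[{\sc Main Theorem}]\label{thm:main}
Let $r=2$, and let $(C,\bm p)$ be a pointed curve with $C$ stable of genus $g\geq 3$. Consider the condition
\begin{equation}\tag{$*$}\label{eq:star}
\text{every separating node of $C$ has a side of genus $\leq g/2$ and odd degree.}
\end{equation}
\begin{enumerate}
\item If \eqref{eq:star} fails, then $X(C,\bm p)$ is not K-semistable.
\item Suppose that \eqref{eq:star} holds, that $C$ has no separating line, and that $(C,\bm p)$ is very general in its stratum. Then $X(C,\bm p)$ is a K-semistable $\QQ$-Fano variety.
\end{enumerate}
In case (2), let $d$ be the total degree. The rational map $\varphi_d$ from $\Mbar_g$ to the K-moduli space given by $C'\mapsto \SU_{C'}(2,d)$ is regular at $C$, and it sends $C$ to the point represented by $X(C,\bm p)$.
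\end{theorem}

The separating nodes of $C$ are the edges of a tree, so \eqref{eq:star} can be arranged for every $C$ and either parity of $d$. For example, suppose that $C$ has two components meeting in one point. If $d$ is odd, the odd degree goes on the component of smaller genus. If $d$ is even, \emph{both} components must have odd degree. In particular, the Belkale--Gibney degeneration is K-unstable over every curve with a separating node. The same phenomenon occurs in higher rank.

\begin{theorem}\label{thm:higher}
For each $r\geq3$ there is a $g_0$ with the following property. Suppose that $(C,\bm p)$ has a separating node whose sides have genera $g_0\leq g_1\leq g_2$ and degrees $d_1,d_2$. If $g_1=g_2$, assume that $r$ divides $d_1+d_2$. If $X(C,\bm p)$ is K-semistable, then $d_1$ is congruent to $\lfloor r/2\rfloor$ or $\lceil r/2\rceil$ modulo $r$.
\end{theorem}

The proofs rest on one observation. Factorization at a separating node gives a test configuration, whose Futaki invariant is determined by the mean of the weight passing through the node. In rank two this is the only obstruction. On a maximally degenerate curve, each separating node contributes a projective line with four weighted points, two of which coincide. The Futaki invariant is nonnegative exactly when this configuration is semistable in the sense of geometric invariant theory, and we show that this implies K-semistability.

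\medskip
\paragraph{\bf Application}
The Wess--Zumino--Witten connection on conformal blocks is projectively flat, and its residues along the boundary are given by the Sugawara operator $L_0$. This determines the first Chern class of conformal blocks, and so Theorem \ref{thm:main} determines the CM class.

\begin{corollary}\label{cor:cm}
Let $r=2$ and $g\geq 3$. The pullback of the CM line bundle under $\varphi_1$ is a positive multiple of
$$3\lambda-\sum_{0\leq i\leq g/2}b_i\delta_i,$$
where the $b_i$ are the explicit numbers in \eqref{eq:b}. The map $\varphi_1$ contracts the general curve of elliptic tails in $\Delta_1$. In particular, it does not extend to an embedding of $\overline M_g$.
\end{corollary}

\begin{remark}
These results are not a complete solution of \cite[Problem 9]{XZ}. In rank two we do not identify the limit at special points of a stratum, or at curves with a separating line. In higher rank we prove only a necessary condition.
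\end{remark}

The paper is organized as follows. Section \ref{sec:blocks} recalls the algebra of conformal blocks and the criteria for K-semistability that we use. In Section \ref{sec:futaki} we compute the Futaki invariant at a separating node, and prove Theorem \ref{thm:higher} and the first part of Theorem \ref{thm:main}. Section \ref{sec:degenerate} describes the algebra on a maximally degenerate curve. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}, and Corollary \ref{cor:cm} is proved in Section \ref{sec:cm}. Appendix \ref{sec:app} determines the sign of an integral over $\SU(r)$.

\section{Conformal blocks and K-semistability}\label{sec:blocks}

\subsection{The algebra of conformal blocks}\label{sec:facts}

Let $V_k(C,\bm q;\vec\nu)$ be the space of conformal blocks (the dual of the space of coinvariants) for $\mathfrak{sl}_r$ at level $k$, with weights $\vec\nu$ at the points $\bm q$. We use the following facts.
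\begin{enumerate}
\item[(C1)] These spaces form vector bundles on $\Mbar_{g,n}$, with ranks given by the Verlinde formula \cite{TUY,Faltings}. Their sum over all $k$ and $\vec\nu$ is a sheaf of commutative algebras \cite{Manon}, whose fibers are finitely generated \cite{MY}.
\item[(C2)] If $\widetilde C$ is the normalization of $C$ at a node, then
$$V_k(C,\bm q;\vec\nu)\,\cong\,\bigoplus_{\mu}V_k(\widetilde C,\bm q,q',q'';\vec\nu,\mu,\mu^*).$$
The product of the summands $\mu$ and $\mu'$ lies in the sum of the summands $\mu''\leq\mu+\mu'$, for the dominance order. Its component of weight $\mu+\mu'$ is the product in the algebra of $\widetilde C$ \cite{TUY,Manon}.
\item[(C3)] On a stable curve of genus zero, conformal blocks embed in the invariants of the corresponding tensor product, compatibly with the Cartan product \cite{Fakhruddin,Manon}.
\end{enumerate}
We write $A(C,\bm p)=\bigoplus_kV_k(C,\bm p)$. It is finitely generated, being a ring of torus invariants of the algebra in (C1). We polarize $X(C,\bm p)$ by the $\QQ$-line bundle $\Theta=\mathcal O(1)$.

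\subsection{Two criteria}

Let $(X,\Theta)$ be a polarized variety. A finitely generated decreasing filtration of its coordinate ring defines a test configuration. If the mean of the jumping numbers in degree $k$ is $e_0k+e_1+o(1)$, then the Donaldson--Futaki invariant is
\begin{equation}\label{eq:DF}
\DF=-2e_1,
\end{equation}
and $(X,\Theta)$ is K-semistable if $\DF\geq0$ for every test configuration \cite{BHJ}.

Now let $X$ be $\QQ$-Fano. For a divisorial valuation $v$, let $A_X(v)$ be its log discrepancy. Let $S(v)$ be the limit, as $m\to\infty$, of the mean of $v/m$ over a basis of $H^0(X,-mK_X)$ adapted to $v$ \cite{BJ}. If a torus $T$ acts on $X$, then $X$ is K-semistable if and only if
\begin{equation}\label{eq:val}
A_X(v)\geq S(v)\quad\text{for all $T$-invariant divisorial valuations $v$};
\end{equation}
see \cite{Zhuang}. K-semistability is unaffected by extension of the ground field \cite{Zhuang}, and it is an open condition in $\QQ$-Gorenstein families of $\QQ$-Fano varieties \cite{BLX}.

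\section{The Futaki invariant at a separating node}\label{sec:futaki}

\subsection{Asymptotics of the Verlinde formula}

Let
$$\alc=\Big\{x\in\RR^r\ \Big|\ \sum x_i=0,\ \ x_1\geq\dots\geq x_r\geq x_1-1\Big\}$$
be the fundamental alcove, with vertices $\omega_0=0,\omega_1,\dots,\omega_{r-1}$, and let $\rho=\sum\omega_j$. Put
$$U(x)=\operatorname{diag}(e^{2\pi \sqrt{-1}x_j}),\qquad J(x)=\prod_{i<j}2\sin\pi(x_i-x_j),\qquad \zeta=e^{-2\pi \sqrt{-1}/r}.$$
Writing $\chi_\nu$ for the irreducible character of highest weight $\nu$, define
$$F_{g,d}(x)=J(x)\sum_{\nu}\frac{\chi_\nu(\zeta^dU(x))}{\chi_\nu(1)^{2g-1}}.$$
Up to a constant, this is Witten's volume function \cite{Witten}.

Fix a separating node of $(C,\bm p)$ with sides of genera $g_1,g_2$ and degrees $d_1,d_2$. If $r\geq 3$, assume that $g_1,g_2\geq2$. For $k$ divisible by $r$, let $\EE_k$ denote the mean over the weights $\mu$ in (C2), each counted with the dimension of its summand. Let $\EE$ denote the mean for the measure $F_{g_1,d_1}F_{g_2,-d_2}\,dx$ on $\alc$. Put $\kappa=k+r$.

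\begin{lemma}\label{lem:verlinde}
For every polynomial $f$ we have $\EE_k\, f\big((\mu+\rho)/\kappa\big)=\EE f+o(1/k)$.
\end{lemma}

\begin{proof}
Only weights $\mu$ in the root lattice $Q$ occur. Put $x=(\mu+\rho)/\kappa$. By the Verlinde formula, a side of genus $h$ and degree $d$ contributes, up to a factor independent of $\mu$,
\begin{equation}\label{eq:verlinde}
J(x)\sum_{\nu}\chi_\nu(\zeta^dU(x))\left(\frac{J(\rho/\kappa)}{J((\nu+\rho)/\kappa)}\right)^{2h-1},
\end{equation}
where $\nu$ runs over the weights of level at most $k$. The summand is invariant under the action of the center of $\SU(r)$ on these weights. In each orbit choose a $\nu$ whose largest barycentric coordinate is the one at $\omega_0$. Then $\langle\alpha,\nu+\rho\rangle\leq(1-1/r)\kappa$ for all roots $\alpha$, and the last factor in \eqref{eq:verlinde} is
$$\chi_\nu(1)^{1-2h}\big(1+O(|\nu+\rho|^2/\kappa^2)\big).$$
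The dimension $\chi_\nu(1)$ is bounded below by a constant times the product of the coordinates of $\nu+\rho$ in the basis of fundamental weights, and $|J\chi_\nu|\leq r!$. Hence, for $h\geq2$, the expression \eqref{eq:verlinde} equals $rF_{h,d}(x)+O(\kappa^{-2}\log\kappa)$, uniformly in $x$. The same bounds show that $F_{h,d}$ is of class $C^1$. It vanishes on the boundary of $\alc$. Replacing $\mu$ by $\mu^*$ changes $F_{h,d}$ into $F_{h,-d}$.

The function $fF_{g_1,d_1}F_{g_2,-d_2}$ vanishes on the boundary together with its gradient. So it extends to a $C^1$ function invariant under the affine Weyl group. The set $(\rho+Q)/\kappa$ is invariant under this group, and Riemann sums of a periodic $C^1$ function over this set have error $o(1/\kappa)$. This proves the lemma when $g_1,g_2\geq 2$.

For $r=2$ and $h=1$, the dimension is $k-\mu+1$ in even degree and $\mu+1$ in odd degree. This is exactly proportional to $F_{1,d}(x)$. The points $(\mu+1)/\kappa$, with $\mu$ even, are the midpoints of a subdivision of $[0,1]$ into equal intervals, so the midpoint rule gives the same estimate.
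\end{proof}

\begin{proposition}\label{prop:futaki}
If $X(C,\bm p)$ is K-semistable, then $\EE\langle x,\omega_j\rangle\geq\langle\rho/r,\omega_j\rangle$ for all $j$.
\end{proposition}

\begin{proof}
Give the summand $\mu$ in (C2) the jumping number $-\langle\mu,\omega_j\rangle$. By (C2) this is a multiplicative decreasing filtration of $A(C,\bm p)$. Its associated graded algebra degenerates to a ring of torus invariants of the algebra of $\widetilde C$, so it is finitely generated by (C1). By Lemma \ref{lem:verlinde}, the mean jumping number is
$$-(k+r)\,\EE\langle x,\omega_j\rangle+\langle\rho,\omega_j\rangle+o(1).$$
By \eqref{eq:DF}, we get $\DF=2\big(r\,\EE\langle x,\omega_j\rangle-\langle\rho,\omega_j\rangle\big)$.
\end{proof}

\subsection{Rank two}

For $r=2$ we use the coordinate $y=x_1-x_2\in[0,1]$. Then $F_{g,0}=2f_g(y)$ and $F_{g,1}=2f_g(1-y)$, where
$$f_g(y)=\sum_{n\geq1}\frac{\sin n\pi y}{n^{2g-1}}.$$
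The inequality of Proposition \ref{prop:futaki} reads $\EE y\geq1/2$.

\begin{lemma}\label{lem:sign}
We have $\EE y\geq 1/2$ if and only if the node has a side of genus $\leq g/2$ and odd degree.
\end{lemma}

\begin{proof}
On $(0,1)$ we have $f_1=\frac\pi2(1-y)$ and $f_{h+1}''=-\pi^2f_h$, and $f_{h+1}$ vanishes at $0$ and $1$. So all $f_h$ are positive.

We claim that $f_{h+1}/f_h$ is strictly increasing. For $h=1$ it equals $\frac{\pi^2}{6}y(2-y)$. Let $h\geq2$. If $f_{h+1}-cf_h$ had two zeros in $(0,1)$, it would have four in $[0,1]$. Its second derivative $-\pi^2(f_h-cf_{h-1})$ would then have two in $(0,1)$, which is excluded by induction. So the ratio is strictly monotone. Its value at $0$ is $\sum n^{-2h}/\sum n^{2-2h}<1$. It exceeds $1$ somewhere, because $f_h$ and $f_{h+1}$ have the same integral against $\sin\pi y$. This proves the claim.

Put $\phi_h(y)=f_h(y)/f_h(1-y)$. Since $f_h\to\sin\pi y$, the claim gives
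$$\phi_1<\phi_2<\dots<1\qquad\text{on }(1/2,1).$$
The ratio of the density of $\EE$ at $y$ to its density at $1-y$ is $\phi_{g_1}^{\epsilon_1}\phi_{g_2}^{\epsilon_2}$, where $\epsilon_i=(-1)^{d_i}$. On $(1/2,1)$ this ratio is less than $1$ if both degrees are even, and greater than $1$ if both are odd. If only $d_1$ is odd, it is greater than, equal to, or less than $1$ according as $g_1<g_2$, $g_1=g_2$, or $g_1>g_2$. The lemma follows.
\end{proof}

Proposition \ref{prop:futaki} and Lemma \ref{lem:sign} prove part (1) of Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:higher}}

Let $dU$ be the probability measure on $\alc$ proportional to $J^2dx$. Let $a_0=1-x_1+x_r$ and $a_j=x_j-x_{j+1}$ be the barycentric coordinates. By Lemma \ref{lem:c}, the number $c=\int a_0\tr U\,dU$ is positive. Multiplication by $\zeta$ acts on $\alc$ by an isometry taking $\omega_j$ to $\omega_{j+1}$. Hence
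$$\int a_j\,dU=\frac1r,\qquad \int a_j\tr U\,dU=\zeta^jc.$$
The functions $y_j=\langle x,\omega_j\rangle$ satisfy $2y_j-y_{j-1}-y_{j+1}=a_j$, with $y_0=y_r=0$. Therefore
$$\int y_j\,dU=\langle\rho/r,\omega_j\rangle,\qquad \int y_j\tr U\,dU=\frac{c\,(\zeta^j-1)}{|1-\zeta|^2}.$$

Put $\varepsilon_i=r^{1-2g_i}$ and $z=\varepsilon_1\zeta^{d_1}+\varepsilon_2\zeta^{-d_2}$. The only nontrivial irreducible representations of dimension at most $r$ are the standard one and its dual. So, as $g_1\to\infty$,
$$F_{g_1,d_1}F_{g_2,-d_2}=J^2\big(1+2\operatorname{Re}(z\tr U)+o(\varepsilon_1)\big),$$
and consequently
$$\EE y_j-\langle\rho/r,\omega_j\rangle=\frac{2c}{|1-\zeta|^2}\operatorname{Re}\big(z(\zeta^j-1)\big)+o(\varepsilon_1).$$

Consider a sequence of K-semistable examples with $g_1\to\infty$ and with $d_1,d_2$ fixed modulo $r$. Along a subsequence, $z/\varepsilon_1$ converges to some $z_\infty$. By the hypothesis of the theorem, either $\varepsilon_2\leq r^{-2}\varepsilon_1$ or $\zeta^{-d_2}=\zeta^{d_1}$. So $z_\infty\neq0$, and its argument differs from that of $\zeta^{d_1}$ by at most $\arcsin r^{-2}<\pi/r$. Proposition \ref{prop:futaki} gives $\operatorname{Re}z_\infty\leq\operatorname{Re}(\zeta^jz_\infty)$ for all $j$, so the argument of $z_\infty$ is within $\pi/r$ of $\pi$. Hence the argument of $\zeta^{d_1}$ differs from $\pi$ by less than $2\pi/r$. This is the required congruence. \qed

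\section{Maximally degenerate curves}\label{sec:degenerate}

From now on $r=2$ and $g\geq 3$, and weights are nonnegative integers.

\subsection{Choice of the curve}

\begin{lemma}\label{lem:graph}
If $C$ has no separating line, then the closure of the stratum of $(C,\bm p)$ contains a pointed curve $(C_0,\bm p_0)$ whose components are three-pointed rational curves, and for which every vertex of the dual graph lies on a cycle. The separating nodes of $C_0$ are the limits of those of $C$.
\end{lemma}

\begin{proof}
Degenerate each component to an irreducible rational nodal curve. Every vertex now lies on a cycle. Given a vertex, choose two half-edges at it that lie on a common cycle. Replace the vertex by a chain joining these two half-edges, and attach the other half-edges and the markings to the chain, one at each vertex. The new edges lie on the chosen cycle, and nonseparating edges stay nonseparating. Repeat this at each vertex.
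\end{proof}

The algebra of a three-pointed line is the polynomial ring on the four blocks of level one, with weights $000$, $110$, $101$, $011$. The monomial of level $k$ and weights $(a,b,c)$ has exponents
\begin{equation}\label{eq:exp}
k-\tfrac12(a+b+c),\quad \tfrac12(a+b-c),\quad\tfrac12(a-b+c),\quad\tfrac12(-a+b+c).
\end{equation}
On a component carrying a marked point we have $c=k$, which forces $a+b=k$. We suppress these vertices and obtain a trivalent graph $\Gamma$ of genus $g$. The weights $a,a'$ at the two ends of an edge of $\Gamma$ satisfy
\begin{equation}\label{eq:glue}
a'=a\qquad\text{or}\qquad a'=k-a,
\end{equation}
according to the parity of the number of marked points on the edge. The separating edges, or \emph{bridges}, carry no marked points, and no two of them share a vertex.

Filter $A(C_0,\bm p_0)$ by the sum of the weights at the nonseparating nodes, and let $B$ be the associated graded algebra. Filter $B$ by the sum of the weights at the bridges, and let $B^{tor}$ be the associated graded algebra. By (C2), $B^{tor}$ is the algebra of the semigroup of weightings that satisfy \eqref{eq:glue} and for which the numbers \eqref{eq:exp} are nonnegative integers at every vertex. These toric algebras are well known \cite{BW,Manon}. Let $P$ be the slice $k=1$ of the corresponding cone. We write $\EE$ also for the mean over $P$. By Lemma \ref{lem:verlinde}, this agrees with the earlier notation for the weight $y$ at a bridge.

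For a cycle of $\Gamma$, replacing every weight $a$ along the cycle by $k-a$ permutes the functions \eqref{eq:exp}. This defines an involution of $P$, which we call a \emph{flip}. In particular,
\begin{equation}\label{eq:mean}
\text{the weight at a nonseparating edge has mean $1/2$ on $P$.}
\end{equation}

\subsection{The Fano property}

\begin{definition}
A finitely generated graded algebra $R$, with $R_0$ the ground field, is \emph{good} if:
\begin{itemize}
\item it is a normal domain with rational singularities;
\item $\omega_R\cong R(-4)$;
\item the locus in $\Spec R$ where the stabilizer in $\mathbb G_m$ is larger than the generic stabilizer has codimension at least two.
\end{itemize}
\end{definition}

If $R$ is good, then $\Spec R$ has canonical singularities, and it is a quasi-\'etale cover of the spectrum of any Veronese subring. Hence $\Proj R$ is a $\QQ$-Fano variety with $-K\sim4\Theta$.

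\begin{lemma}\label{lem:deform}
Let $\mathcal R$ be a graded algebra over a local ring of a smooth variety, with free graded pieces of finite rank. If its special fiber is good, then all fibers are good, and $\Proj\mathcal R$ is a $\QQ$-Gorenstein family of $\QQ$-Fano varieties. If moreover its special fiber is K-semistable, then so are all its fibers.
\end{lemma}

\begin{proof}
By Nakayama's lemma, $\mathcal R$ is finitely generated. Normality, the Gorenstein property and rational singularities \cite{Elkik} are preserved under flat deformation. The relative dualizing module commutes with base change, so it is free on a generator of degree four. The dimension of the fixed locus of a finite subgroup of $\mathbb G_m$ is upper semicontinuous. The last statement is the openness of K-semistability.
\end{proof}

\begin{lemma}\label{lem:good}
The algebras $B^{tor}$, $B$ and $A(C_0,\bm p_0)$ are good.
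\end{lemma}

\begin{proof}
The algebra $B^{tor}$ is a normal toric algebra. Consider the weighting of level $4$ with all weights equal to $2$. All the functions \eqref{eq:exp} take the value $1$ on it. So it generates the ideal of interior monomials, which is the canonical module.

Each function in \eqref{eq:exp} takes the value $\pm1$ on a lattice vector of level zero: change by $2$ the weight of an edge at that vertex which is not a loop. So the lattice spanned by any facet contains vectors of all the levels that occur. This is the condition on stabilizers.

The other two algebras are good by Lemma \ref{lem:deform}, applied to Rees algebras.
\end{proof}

\subsection{The algebra at a bridge}\label{sec:bridge}

Let $e$ be a bridge. Let $R_e$ be the algebra of conformal blocks of the four-pointed nodal curve formed by the two components at its ends. Denote the weights by $(a,b)$ on one side and $(c,d)$ on the other. There are eight blocks of level one:
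$$\begin{array}{llll}
x_0=[0000],&x_1=[1100],&x_2=[1010],&x_3=[1001],\\
x'_0=[1111],&x'_1=[0011],&x'_2=[0101],&x'_3=[0110].
\end{array}$$
The weight at $e$ is $0$ for $x_0,x_0',x_1,x_1'$ and $1$ for the others. Put $z_i=x_ix_i'$. By (C2) and \eqref{eq:exp}, the associated graded algebra of $R_e$ is
$$\CC[x_i,x_i']/(z_0-z_1,\ z_2-z_3).$$
Hence $R_e$ is generated by the eight blocks, subject to two linear relations among the $z_i$; compare \cite{SX}. So the $z_i$ span a plane $W_e$. The elements $z_0$ and $z_1$ are proportional, since both lie in the one-dimensional summand of weight $0$ at $e$. By (C3), the elements $z_1,z_2,z_3$ map to nonzero multiples of the invariants $[12][34]$, $[13][24]$, $[14][23]$. No two of these are proportional. Thus the $z_i$ define four points on a projective line, of which exactly the first two coincide.

For a monomial of level $k$ and weights $(a,b,c,d)$, let $l_i$ be the exponent of $x_i$ minus that of $x_i'$. Then
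\begin{align*}
l_0&=k-\tfrac12(a+b+c+d),& l_1&=\tfrac12(a+b-c-d),\\
l_2&=\tfrac12(a-b+c-d),& l_3&=\tfrac12(a-b-c+d).
\end{align*}
The corresponding weight space of $R_e$ is $\Sym^{s}W_e$ multiplied by $\prod_{l_i>0}x_i^{l_i}\prod_{l_i<0}(x_i')^{-l_i}$, where
\begin{equation}\label{eq:level}
2s+\sum_i|l_i|=k.
\end{equation}
We regard $s$ and the $l_i$ as functions on $P$.

\begin{proposition}\label{prop:git}
Suppose that $\EE y\geq1/2$ at the bridge $e$. Given a point of the projective line, let $I$ be the set of those $i$ for which $z_i$ vanishes at it. Then
$$\EE\Big(s+\sum_{i\in I}|l_i|\Big)\leq\frac12.$$
\end{proposition}

\begin{proof}
The half-edges with weights $a,b$ lie on a cycle, which stays on one side of $e$. Its flip takes $l_0$ to $l_1$ and $l_2$ to $-l_3$. So $\EE|l_0|=\EE|l_1|$ and $\EE|l_2|=\EE|l_3|$.

In a given weight space of $R_e$, the weight at $e$ takes each of the values $|l_2|+|l_3|+2j$, for $0\leq j\leq s$, exactly once. Using \eqref{eq:level}, we find
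$$\EE y=\EE\big(|l_2|+|l_3|+s\big)=\tfrac12+\EE|l_2|-\EE|l_0|.$$
So $\EE|l_0|\leq\EE|l_2|$. By \eqref{eq:level} again, the assertion is equivalent to
$$\sum_{i\in I}\EE|l_i|\leq\sum_{i\notin I}\EE|l_i|.$$
This holds in each of the possible cases $I=\emptyset$, $\{0,1\}$, $\{2\}$, $\{3\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $X_0=\Proj B$. The grading by the weights $u$ at the nonseparating edges gives an action of a torus $T$ on $X_0$. We verify \eqref{eq:val} for this action. When $\Gamma$ has a single bridge the action has complexity one, and the argument is in the spirit of Ilten--S\"u\ss\ \cite{IS}.

\subsection{A monomial bound for valuations}

For a nonzero polynomial $f\in\CC[t_1,\dots,t_m]$, let $\ini(f)\in\mathbb N^m$ be its lexicographically smallest exponent. The next lemma is a variant of the degeneration to monomial ideals used for toric varieties in \cite{BJ}.

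\begin{lemma}\label{lem:lex}
Let $\nu$ be a divisorial valuation over $\mathbb A^m$, and suppose that the closure of its center contains the origin. There is a $w\in\RR^m_{\geq0}$ with $\sum w_i=A_{\mathbb A^m}(\nu)$ such that
$$\nu(f)\leq\langle w,\ini(f)\rangle\qquad\text{for all }f\neq0.$$
\end{lemma}

\begin{proof}
Put $A=A_{\mathbb A^m}(\nu)$. A suitable one-parameter subgroup degenerates $f$ to the monomial with exponent $\ini(f)$. By semicontinuity of log canonical thresholds \cite{DK},
$$\nu(f)\leq A/\lct_0(f)\leq A\max_i\ini(f)_i.$$
So the vectors $A\ini(f)-\nu(f)(1,\dots,1)$ avoid the open negative orthant. They form a semigroup, and hence the convex cone that they generate avoids it too. A separating hyperplane gives a nonzero $w\geq0$ that pairs nonnegatively with all of them. Normalize it by $\sum w_i=A$.
\end{proof}

For the trivial valuation, the lemma holds with $w=0$.

\subsection{Log discrepancies}

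Let $R$ be the tensor product of the algebras $R_e$, over all bridges, and of the polynomial rings at the remaining vertices. By (C2), $B=R^H$, where $H$ is the torus that imposes equality of the levels and the conditions \eqref{eq:glue}. By Section \ref{sec:bridge}, each nonzero weight space $B_{k,u}$ is a monomial times $\bigotimes_e\Sym^{s_e}W_e$. In particular, $\CC(X_0)^T$ is the function field of $Y=\prod_e\Proj\Sym W_e$, a product of projective lines.

Let $v$ be a $T$-invariant divisorial valuation over $X_0$, and let $\nu$ be its restriction to $\CC(Y)$. Choose a closed point $(q_e)$ in the closure of the center of $\nu$ on $Y$. Choose a basis $\ell_e,\ell_e'$ of $W_e$ with $\ell'_e(q_e)=0$, and put $t_e=\ell'_e/\ell_e$. Let $\sigma\in B$ be the product of the $\ell_e^2$ and of all the variables at the remaining vertices. It has level $4$, and its weight at each nonseparating edge is $2$.

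\begin{lemma}\label{lem:A}
We have $A_{X_0}(v)=A_Y(\nu)+v(\sigma)$.
\end{lemma}

\begin{proof}
The standard volume form in the variables $x_i,x_i'$ is $\pm\bigwedge_i dz_i\wedge d\log x_i$. Its residue along the two linear relations among the $z_i$ generates $\omega_{R_e}$. Up to a constant, this residue is
$$\ell_e^2\;dt_e\wedge d\log\ell_e\wedge\bigwedge_id\log x_i.$$
So $\omega_R$ is generated by $\sigma\bigwedge_edt_e$, wedged with the logarithmic differentials of the remaining coordinates. Contract this generator with a basis of the vector fields induced by $H$. The result is regular on the smooth locus of $\Spec R$. It is the pullback of the form
$$\Omega=\sigma\,\bigwedge_edt_e\wedge\bigwedge_jd\log\chi_j$$
on $\Spec B$, where the $\chi_j$ form a basis of the $H$-invariant Laurent monomials in those remaining coordinates. Every prime divisor of $\Spec B$ is dominated by a prime divisor of $\Spec R$, so $\Omega$ has no poles. It has degree four, and so it generates $\omega_B$ by Lemma \ref{lem:good}.

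It follows that the form $\eta=\bigwedge_edt_e\wedge\eta_T$ on $X_0$, where $\eta_T$ is the invariant volume form on the orbits, has divisor $-\operatorname{div}(\sigma)$. Thus $A_{X_0}(v)-v(\sigma)$ is the log discrepancy of $v$ with respect to $\eta$. Since $v$ is $T$-invariant, it is a monomial extension of $\nu$ to $\CC(Y)(T)$. As $\eta_T$ has logarithmic poles, this log discrepancy is $A_Y(\nu)$.
\end{proof}

\subsection{K-semistability of the special fiber}

\begin{proposition}\label{prop:X0}
If \eqref{eq:star} holds, then $X_0$ is K-semistable.
\end{proposition}

\begin{proof}
We keep the notation above. Let $w=(w_e)$ be given by Lemma \ref{lem:lex} for $\nu$ and the coordinates $t_e$. Let $I_e$ be the set of $i$ with $z_{e,i}(q_e)=0$.

The space $B_{k,u}$ consists of the elements $m_{k,u}f$. Here $f$ is a polynomial of degree at most $s_e$ in each $t_e$, and $m_{k,u}$ is the monomial of $B_{k,u}$ multiplied by $\prod_e\ell_e^{s_e}$. By \eqref{eq:level}, the factor of $m_{k,u}^2$ at a bridge is
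$$\ell_e^{\,k}\,\prod_i(x_{e,i}/x'_{e,i})^{l_{e,i}}\prod_i(z_{e,i}/\ell_e)^{|l_{e,i}|}.$$
The $l_{e,i}$ and the exponents \eqref{eq:exp} are linear in $(k,u)$. So there is a linear function $\Lambda$ such that
$$v(m_{k,u})=\Lambda(k,u)+\frac12\sum_{e,i}|l_{e,i}|\,\nu(z_{e,i}/\ell_e)\ \leq\ \Lambda(k,u)+\frac12\sum_ew_e\sum_{i\in I_e}|l_{e,i}|.$$
For $\sigma$ all the $l_{e,i}$ vanish. Hence, by \eqref{eq:mean},
$$v(\sigma)=\Lambda(4;2,\dots,2)=4\,\EE\Lambda.$$

Choose a basis of the polynomials $f$ that is adapted both to $\nu$ and to $\ini$. This is possible for any two filtrations of a vector space. The exponents $\ini(f)$ then run once through the lattice points of the box $\prod_e[0,s_e]$. By Lemma \ref{lem:lex}, the mean of $\nu$ over this basis is at most $\frac12\sum_ew_es_e$.

Since $v$ is $T$-invariant, the union of these bases over all $u$ gives a basis of $B_k$ adapted to $v$. Let $k\to\infty$ and recall that $-K_{X_0}\sim4\Theta$. We obtain
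$$S(v)\ \leq\ v(\sigma)+2\sum_ew_e\,\EE\Big(s_e+\sum_{i\in I_e}|l_{e,i}|\Big).$$
By Lemma \ref{lem:sign} and Proposition \ref{prop:git}, the right-hand side is at most
$$v(\sigma)+\sum_ew_e=v(\sigma)+A_Y(\nu).$$
This equals $A_{X_0}(v)$ by Lemma \ref{lem:A}, so \eqref{eq:val} holds.
\end{proof}

\subsection{Proof of the Main Theorem}

Part (1) was proved in Section \ref{sec:futaki}. For part (2), choose $(C_0,\bm p_0)$ as in Lemma \ref{lem:graph}. It satisfies \eqref{eq:star}. Apply Lemma \ref{lem:deform} to the Rees algebra that degenerates $A(C_0,\bm p_0)$ to $B$. By Proposition \ref{prop:X0}, the variety $X(C_0,\bm p_0)$ is K-semistable.

The closure of the stratum of $(C,\bm p)$ is the image of a product of stacks $\Mbar_{h,n}$, which is smooth and irreducible. Apply Lemma \ref{lem:deform} to the algebra of conformal blocks over a local ring of a chart of this product at $(C_0,\bm p_0)$. We find that, at the generic point of the stratum, the algebra is good and its $\Proj$ is K-semistable. Everything is defined over $\overline\QQ$, and a very general complex point of the stratum is a geometric generic point over $\overline\QQ$. This proves (2).

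Finally, apply Lemma \ref{lem:deform} over a local ring of a chart of $\Mbar_{g,d}$ at $(C,\bm p)$. This gives a $\QQ$-Gorenstein family of K-semistable $\QQ$-Fano varieties, whose generic fiber is the moduli space of bundles on the generic curve. So the composition of $\varphi_d$ with the forgetful map is regular at $(C,\bm p)$, with value $X(C,\bm p)$. The forgetful map is smooth at this point, so $\varphi_d$ is regular at $C$. \qed

\section{The CM line bundle}\label{sec:cm}

We now prove Corollary \ref{cor:cm}. Define
\begin{align*}
G_0(y)&=\sum_{n\geq1}(-1)^{n-1}\frac{\sin^2n\pi y}{n^{2g-2}},\\
G_i(y)&=f_i(1-y)f_{g-i}(y)\qquad(1\leq i\leq g/2),
\end{align*}
and put
\begin{equation}\label{eq:b}
b_i=\int_0^1y^2G_i\,dy\ \Big/\int_0^1G_i\,dy.
\end{equation}

\subsection{The class}

Let $\mathcal U\subset\Mbar_{g,1}$ be the complement of the boundary divisors on which the marked point lies on the side of strictly larger genus. The classes $\lambda,\psi,\delta_i$ form a basis of $\operatorname{Pic}(\mathcal U)_\QQ$. The fibers $X(C,p)$ are K-semistable over $\mathcal M_{g,1}$ by \cite[Theorem 1.1]{CR}, and over the generic points of the boundary of $\mathcal U$ by Theorem \ref{thm:main}. So this family defines $\varphi_1$ away from a subset of codimension two, and it suffices to compute its CM class.

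By Grothendieck--Riemann--Roch, the CM class is a positive multiple of the constant term in the large $k$ expansion of $c_1(V_k^*)/\operatorname{rk}V_k$. Let $h_\mu=\mu(\mu+2)/4\kappa$ be the lowest eigenvalue of $L_0$ on the integrable module of weight $\mu$. The first Chern class is given by
$$\frac{c_1(V_k^*)}{\operatorname{rk}V_k}=\frac{3k}{2\kappa}\lambda+h_k\psi-\sum_i\EE_k(h_\mu)\,\delta_i,$$
where the mean is taken over the factorization at a node of type $i$ \cite{Fakhruddin,MOPPZ}. We have $h_k=k/4$. With $y=(\mu+1)/\kappa$, we have $h_\mu=\kappa y^2/4-1/4\kappa$. For $i\geq1$, Lemma \ref{lem:verlinde} gives
$$\EE_k(h_\mu)=\frac{(k+2)b_i}{4}+o(1).$$
At a nonseparating node, the dimension of the summand $\mu$ is proportional to
$$\sum_{n=1}^{\kappa-1}(-1)^{n-1}\sin^2(n\pi y)\left(\frac{\pi/\kappa}{\sin(n\pi/\kappa)}\right)^{2g-2}=2G_0(y)+O(\kappa^{-2}).$$
Since $G_0$ is of class $C^1$ and vanishes at $0$ and $1$, the same formula holds for $i=0$. So the constant term is $\frac12\big(3\lambda-\sum b_i\delta_i\big)$.

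\subsection{Elliptic tails}

Put $Z(s)=\sum_{n\geq 1}(-1)^{n-1}n^{-s}$ and $\gamma=Z(2g)/\pi^2Z(2g-2)$. Integrating term by term in \eqref{eq:b}, we get
$$b_0=\frac13-\frac\gamma2,\qquad b_1=1-6\gamma.$$
Let $\Sigma\subset\Mbar_g$ be the curve obtained by attaching a pencil of plane cubics to a general pointed curve of genus $g-1$. On $\Sigma$ we have $\lambda=1$, $\delta_0=12$, $\delta_1=-1$, and $\delta_i=0$ for $i\geq2$. So the degree of our class on $\Sigma$ is
$$3-12b_0+b_1=0.$$
The map $\varphi_1$ is regular at the general point of $\Sigma$. Hence the CM degree of the image of $\Sigma$ is at most the degree of the pullback class on $\Sigma$, which is zero. Since the CM line bundle is ample, $\Sigma$ is contracted. This completes the proof of Corollary \ref{cor:cm}. \qed

\appendix

\section{An integral over the alcove}\label{sec:app}

\begin{lemma}\label{lem:c}
For every $r\geq2$, the integral $c=\int_\alc(1-x_1+x_r)\tr U\,dU$ is a positive real number.
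\end{lemma}

\begin{proof}
Extend $1-x_1+x_r$ from $\alc$ to a function invariant under the affine Weyl group. The extension is the periodization, over the root lattice, of
$$x\longmapsto\max(0,\ 1-\max_ix_i+\min_ix_i).$$
This is the length of the set of $t$ for which $x+t(1,\dots,1)$ lies in the cube $[-\frac12,\frac12]^r$. So its Fourier transform at a vector $\xi$ with $\sum\xi_i=0$ is a positive constant times $\prod_i\sin(\pi\xi_i)/\pi\xi_i$. By the Weyl character formula, $c$ is therefore a positive multiple of
$$D=\det\left[\frac{\sin\pi(\nu_i-\rho_j)}{\pi(\nu_i-\rho_j)}\right]_{i,j},\qquad\nu=\rho+\omega_1.$$
Put $n_1=0$, $n_i=i$ for $i\geq2$, and $\xi_i=n_i+1/r$. Then $\nu_i-\rho_j=j-\xi_i$, and the $(i,j)$ entry is $(-1)^{j-n_i}\sin(\pi/r)/\pi(\xi_i-j)$. Since $\sum j-\sum n_i=1$, Cauchy's formula gives
$$D=-\left(\frac{\sin(\pi/r)}{\pi}\right)^r\ \frac{\prod_{i<j}(\xi_j-\xi_i)(i-j)}{\prod_{i,j}(\xi_i-j)}.$$
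The numerator has $\binom r2$ negative factors, and the denominator has $\binom r2+1$. So $D>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Conformal blocks and generalized theta functions}, Comm. Math. Phys. \textbf{164} (1994), 385--419.

\bibitem{BG} P. Belkale and A. Gibney, \emph{On finite generation of the section ring of the determinant of cohomology line bundle}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem{BLX} H. Blum, Y. Liu, and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem{BHJ} S. Boucksom, T. Hisamoto, and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

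\bibitem{BW} W. Buczy\'nska and J. Wi\'sniewski, \emph{On geometry of binary symmetric models of phylogenetic trees}, J. Eur. Math. Soc. \textbf{9} (2007).

\bibitem{CR} I. Cheltsov and J. Ross, \emph{K-stability of moduli spaces of rank-two bundles over curves}, arXiv:2612.49442.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{Elkik} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978).

\bibitem{Fakhruddin} N. Fakhruddin, \emph{Chern classes of conformal blocks}, Compact moduli spaces and vector bundles, Contemp. Math., vol. 564, 2012, pp. 145--176.

\bibitem{Faltings} G. Faltings, \emph{A proof for the Verlinde formula}, J. Algebraic Geom. \textbf{3} (1994), 347--374.

\bibitem{IS} N. Ilten and H. S\"u\ss, \emph{K-stability for Fano manifolds with torus action of complexity 1}, Duke Math. J. \textbf{166} (2017).

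\bibitem{Keller} Keller, theorem on rank two bundles over a general curve, as quoted in \cite[\S1.3]{CR} and after Problem 9 in \cite{XZ}.

\bibitem{LS} Y. Laszlo and C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 499--525.

\bibitem{LXZ} Y. Liu, C. Xu, and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022), 507--566.

\bibitem{Manon} C. Manon, \emph{The algebra of conformal blocks}, J. Eur. Math. Soc. \textbf{20} (2018), arXiv:0910.0577.

\bibitem{MOPPZ} A. Marian, D. Oprea, R. Pandharipande, A. Pixton, and D. Zvonkine, \emph{The Chern character of the Verlinde bundle over $\Mbar_{g,n}$}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem{MY} H.-B. Moon and S.-B. Yoo, \emph{Finite generation of the algebra of type A conformal blocks via birational geometry II: higher genus}, arXiv:1810.13136.

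\bibitem{SX} B. Sturmfels and Z. Xu, \emph{Sagbi bases of Cox--Nagata rings}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem{TUY} A. Tsuchiya, K. Ueno, and Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math., vol. 19, 1989, pp. 459--566.

\bibitem{WW} J. Wang and X. Wen, \emph{Stability of representation cohomology sheaves on moduli spaces of bundles}, arXiv:2610.01481.

\bibitem{Witten} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. \textbf{141} (1991).

\bibitem{XZ20} C. Xu and Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. \textbf{192} (2020).

\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem{Zhuang} Z. Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, Invent. Math. \textbf{226} (2021).

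\end{thebibliography}

\end{document}
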